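\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]

\DeclareMathOperator\spec{spectrum}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}

\title{On the growth and divergence of the partial sums of Dirichlet series in Hardy spaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\pagestyle{plain}
\begin{abstract}
We construct analogues of the Fej\'er polynomials for Dirichlet series and prove that the norm of the $N$-th partial sum operator has exact order $\log N$ on $\mathcal H^\infty$ and $\log N/\log\log N$ on $\mathcal H^1$. We also construct one bounded Dirichlet series whose partial sums reach the order $\log N$ at every point of the imaginary axis, and we find the sharp constant for series which involve finitely many primes.
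\end{abstract}
\maketitle

\section{Introduction and notation.}

\par Let $G$ be the compact group of all homomorphisms $\chi$ of the multiplicative group $\mathbb Q_+$ of positive rationals into the unit circle $\mathbb T$. The values of $\chi$ at the primes $p_1<p_2<\ldots$ identify $G$ with $\mathbb T^\infty$. Integrals with no indicated measure, and the norms $\|\cdot\|_p$, refer to the Haar probability measure of $G$. Every $f\in L^1(G)$ has a Fourier series $\sum_{r\in\mathbb Q_+}\widehat f(r)\chi(r)$, and $\spec(f)$ is the set of $r$ with $\widehat f(r)\neq0$. If this set is finite, $f$ is a trigonometric polynomial.
\begin{definition}
For $1\leq p\leq\infty$, $\mathcal H^p$ is the space of all $f\in L^p(G)$ with $\spec(f)\subseteq\mathbb N$. We identify $f$ with the Dirichlet series $\sum_{n\geq1}\widehat f(n)n^{-s}$ and, for real $x>0$, we write
$$S_x(f,s)=\sum_{n\leq x}\widehat f(n)n^{-s}.$$
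The corresponding element of $\mathcal H^p$ is $S_xf$.
\end{definition}
\par The value of a Dirichlet polynomial at $s=it$ is its value at the point $\chi_t(r)=r^{-it}$ of $G$. By \cite{HLS}, $\mathcal H^\infty$ is the space of Dirichlet series which converge to a bounded function in $\re s>0$, with the supremum norm. The closure $\mathcal A$ of the Dirichlet polynomials in $\mathcal H^\infty$ plays the role of the disc algebra.
\begin{definition}
The Lebesgue constant $\Lambda_p(N)$ is the norm of $S_N$ on $\mathcal H^p$. We write $\Lambda_{p,d}(N)$ for its norm on the subspace $\mathcal H^p_d$ of the series supported on the integers whose prime factors are among $p_1,\ldots,p_d$.
\end{definition}
\par We begin with what is known about these constants. For $1<p<\infty$ they are bounded, by Helson's theorem on conjugate functions (see \cite{He} and \cite{AOS}). So only the two endpoints are in question.
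\par For $p=\infty$, Balasubramanian, Calado and Queff\'elec \cite{BCQ} proved that $\Lambda_\infty(N)=O(\log N)$. This is the quantitative form of Bohr's theorem on the uniform convergence of bounded Dirichlet series.
\par For $p=1$, Bondarenko, Brevig, Saksman and Seip \cite{BBSS} proved that $\Lambda_1(N)=O(L(N))$, where
$$L(N)=\frac{\log N}{\log\log N}.$$
\par In the opposite direction, power series in $z=2^{-s}$ show that both constants are at least a multiple of $\log\log N$. More precisely, Landau's theorem \cite{La} says that $\Lambda_{\infty,1}(N)\sim\frac1\pi\log\log N$. Konyagin, Queff\'elec, Saksman and Seip \cite{KQSS} showed that $\Lambda_{\infty,d}(N)$ is of order $\log\log N$ for every fixed $d$.
\par Finally, Bayart, Konyagin and Queff\'elec \cite{BKQ} found a series in $\mathcal A$ which diverges at every point of the imaginary axis.
\par Thus at each endpoint there is an exponential gap, and the problem is to find the true order of growth (see \cite{SS}, \cite{BBSS} and \cite{KQSS}). We know of no earlier lower bound of larger order than $\log\log N$ for either constant. In sections 2 and 4 we solve the problem by proving that
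$$\frac1{2\pi}\leq\varliminf\frac{\Lambda_\infty(N)}{\log N}\leq\varlimsup\frac{\Lambda_\infty(N)}{\log N}\leq\frac1\pi,$$
$$\frac{2(1-\log2)}{3\pi}\leq\varliminf\frac{\Lambda_1(N)}{L(N)}\leq\varlimsup\frac{\Lambda_1(N)}{L(N)}\leq\frac1{2\pi}.$$
We do not decide whether these ratios converge. In section 3 we show that the order $\log N$ is attained by a single $f\in\mathcal H^\infty$ at all points of the imaginary axis, and we deduce the theorem of \cite{BKQ} with the best possible rate. In section 5 we prove that $\varlimsup\Lambda_{p,d}(N)/\log\log N=d/\pi$ for $p=1$ and $p=\infty$. A few questions are collected at the end.
\par We follow the scheme used by Papachristodoulos and Papadimitrakis \cite{PP} in the disc algebra. One takes Fej\'er polynomials, which are uniformly bounded but have a large partial sum at the centre of their spectrum, shifts them into successive blocks of positive frequencies, and adds them up. For Dirichlet series the obstacle is that a Fej\'er polynomial lives on a geometric progression, and such a progression has only $O(\log N)$ integer terms up to $N$. For $p=\infty$ we replace the progression by the products of two interlaced sequences. For $p=1$ we shift a positive kernel in many variables so that its centre falls at $N$.
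\par The other tools are classical. Dirichlet polynomials were built from bilinear forms already by Toeplitz \cite{T}, and Hilbert's matrix is the standard example of a matrix with a large triangular truncation (see \cite{KP}). We also use the $L\log L$ theorems of M. Riesz and Zygmund (see \cite{Z}, Ch VII, and \cite{Pi} for the constants) and Weissler's inequality \cite{W}.
\par Absolute positive constants, not always the same, are all written as $C$. As in \cite{PP}, $\mathcal B\prec\mathcal B'$ means $\max\mathcal B<\min\mathcal B'$.

\section{Fej\'er polynomials and the Lebesgue constants of $\mathcal H^\infty$.}

\par Let $K\geq2$. We say that two sequences of positive integers $a_1,\ldots,a_K$ and $b_1,\ldots,b_K$ are \emph{interlaced at} $N$ if
$$a_jb_k\leq N\quad\Longleftrightarrow\quad j\leq k.$$
Then $(a_j)$ is strictly increasing and $(b_k)$ is strictly decreasing. To such a pair we attach the Dirichlet polynomial
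$$Q(s)=\frac1K\sum_{j\neq k}\frac{(a_jb_k)^{-s}}{k-j}.$$
\par For example, if $a_j=2^j$, $b_k=2^{K-k}$ and $N=2^K$, then
$$Q(s)=\sum_{0<|m|<K}\Big(1-\frac{|m|}K\Big)\frac{z^{K-m}}m,\qquad z=2^{-s},$$
which is a shifted Fej\'er polynomial with Ces\`aro weights. Its two main properties hold for every interlaced pair.
\par Indeed, $\sum_{m\neq0}e^{im\theta}/m$ is the Fourier series of $i(\pi-\theta)$ on $(0,2\pi)$. Hence, for all $\chi\in G$,
$$Q(\chi)=\frac1{2\pi K}\int_0^{2\pi}i(\pi-\theta)\Big(\sum_{j=1}^K\chi(a_j)e^{ij\theta}\Big)\Big(\sum_{k=1}^K\chi(b_k)e^{-ik\theta}\Big)d\theta.$$
The Cauchy--Schwarz inequality and Parseval's identity give
\begin{equation}\label{bound}
\|Q\|_\infty\leq\pi.
\end{equation}
On the other hand, $S_N$ keeps exactly the terms with $j<k$, and so
\begin{equation}\label{large}
S_N(Q,0)=\sum_{m=1}^{K-1}\Big(1-\frac mK\Big)\frac1m\geq\log K-1.
\end{equation}
\par It remains to find a long interlaced pair. For $N\geq4$ we take
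\begin{equation}\label{choice}
K=\lfloor\sqrt N\rfloor,\qquad a_j=j,\qquad b_k=\lfloor N/k\rfloor.
\end{equation}
Since $K^2\leq N$, we have $b_k\geq K\geq k$, and therefore
\begin{equation}\label{floor}
kb_k\leq N<kb_k+k\leq\Big(1+\frac1K\Big)kb_k\leq(k+1)b_k.
\end{equation}
Thus the pair \eqref{choice} is interlaced at $N$. We denote its polynomial by $Q_N$. From \eqref{large} and $K\geq\frac12\sqrt N$ we get
\begin{equation}\label{largeN}
S_N(Q_N,0)\geq\tfrac12\log N-2.
\end{equation}
\par For the upper estimates we use the usual smoothing along the points $\chi_t$. If $\phi(x)=\int_{\mathbb R}\kappa(t)e^{-ixt}\,dt$ with $\kappa\in L^1(\mathbb R)$, we set
$$f_\phi(s)=\sum_n\phi(\log n)\widehat f(n)n^{-s}.$$
This is the convolution of $f$ with a measure on $G$ of total variation at most $\int|\kappa(t)|\,dt$. Hence
\begin{equation}\label{conv}
\|f_\phi\|_p\leq\|f\|_p\int_{\mathbb R}|\kappa(t)|\,dt.
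\end{equation}
\par Let $0<h\leq X$, and let $\phi_{X,h}$ be the continuous function which equals $1$ on $[0,X]$, vanishes outside $[-X,X+h]$ and is linear on the two remaining intervals. Its kernel satisfies $|\kappa(t)|\leq\frac{3X}{2\pi}$ and, by an integration by parts,
$$|\kappa(t)|\leq\frac1{2\pi|t|}\Big(\frac2{X|t|}+\min\Big\{1,\frac2{h|t|}\Big\}\Big).$$
Using the first bound for $|t|\leq1/X$ and the second for $|t|>1/X$, we obtain
\begin{equation}\label{trap}
\|f_\phi\|_p\leq\Big(\frac1\pi\log\frac Xh+3\Big)\|f\|_p,\qquad\phi=\phi_{X,h}.
\end{equation}
For $X=\log N$ and $h=\log(1+\frac1N)\geq\frac1{2N}$ we have $f_\phi=S_Nf$. Combining this with \eqref{bound} and \eqref{largeN}, we have proved the following.
\begin{theorem}\label{thinf}
For every $N\geq4$,
$$\frac1{2\pi}\log N-1\leq\Lambda_\infty(N)\leq\frac1\pi\log(2N\log N)+3.$$
\end{theorem}

\section{Divergence of maximal order on the whole imaginary axis.}

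\par We need four more properties of $Q_N$. The second one marks the difference from power series: the large partial sum is not confined to a small neighbourhood of one point.
\begin{proposition}\label{prop}
Let $N\geq4$ and $K=\lfloor\sqrt N\rfloor$.\newline
$(i)$ $\spec(Q_N)\subseteq[K,KN]$.\newline
$(ii)$ $|S_N(Q_N,it)|\geq\frac12\log N-2-3|t|$ for all real $t$.\newline
$(iii)$ For every positive $r\neq1$ there is a constant $C_r$ such that $\|S_{N/r}Q_N\|_\infty\leq C_r$ for all large $N$.\newline
$(iv)$ $\|Q_N\|_2\to0$ as $N\to+\infty$.
\end{proposition}
\begin{proof}
$(i)$ This holds because $1\leq j\leq K$ and $K\leq b_k\leq N$.\newline
$(ii)$ For $j<k$, \eqref{floor} gives
$$0\leq\log\frac N{jb_k}\leq\log\frac kj+\frac1K.$$
The function $\log(k/x)/(k-x)$ decreases on $(0,k)$, and its integral over this interval is $\pi^2/6$. Hence
$$|S_N(Q_N,it)-N^{-it}S_N(Q_N,0)|\leq\frac{|t|}K\sum_{j<k}\frac{\log(k/j)+1/K}{k-j}\leq\Big(\frac{\pi^2}6+1\Big)|t|,$$
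and we apply \eqref{largeN}.\newline
$(iii)$ For $0<\theta<1$ we have
\begin{equation}\label{off}
\frac1K\sum_{k=1}^K\,\sum_{1\leq j\leq\theta k}\frac1{k-j}\leq\frac1{1-\theta}.
\end{equation}
Let $r>1$. If $jb_k\leq N/r$, then \eqref{floor} gives $j\leq(1+\frac1K)k/r\leq r^{-1/2}k$ for large $N$. So \eqref{off}, with $\theta=r^{-1/2}$, bounds $S_{N/r}Q_N$.
\par Let $r<1$. If $jb_k>N/r$, then $k<rj$. So \eqref{off}, with $\theta=r$ and with $j,k$ interchanged, bounds $Q_N-S_{N/r}Q_N$. Now we use \eqref{bound}.\newline
$(iv)$ The $b_k$ are distinct. Hence the number of pairs $(j,k)$ with $jb_k=n$ is at most the number of divisors of $n$, which is at most $CN^{1/4}$ for $n\leq N^{3/2}$. By the Cauchy--Schwarz inequality,
$$\|Q_N\|_2^2\leq\frac{CN^{1/4}}{K^2}\sum_{j\neq k}\frac1{(k-j)^2}\leq CN^{-1/4}.\qedhere$$
\end{proof}
\par We now put these polynomials in blocks. Summable coefficients would lose a factor tending to zero. Instead, we multiply each polynomial by a weight which is small where the earlier ones are large.
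\par Fix $0<\epsilon<1$. We construct Dirichlet polynomials $g_j$ with spectra in blocks $\mathcal B_1\prec\mathcal B_2\prec\ldots\,$, so that the functions $\sigma_j=|g_1|+\cdots+|g_j|$ satisfy
\begin{equation}\label{sigma}
\sigma_j<1\ \text{ on }G,\qquad\int\sigma_j<\epsilon.
\end{equation}
\par We start with $\sigma_0=0$ and suppose that $g_1,\ldots,g_{j-1}$ have been chosen. The function $1-\sigma_{j-1}$ is continuous and positive, and its integral exceeds $1-\epsilon$. By the Stone--Weierstrass theorem there is a real trigonometric polynomial $h_j$ with
$$0<h_j<1-\sigma_{j-1},\qquad\widehat{h_j}(1)=\int h_j>1-\epsilon.$$
We choose $m_j,M_j\in\mathbb N$ so that $m_jr$ is an integer in $[1,M_j]$ for every $r\in\spec(h_j)$. In particular $m_j\leq M_j$. For a large $N_j$, to be specified below, we set
$$g_j(\chi)=\frac1\pi\chi(m_j)h_j(\chi)Q_{N_j}(\chi),\qquad n_j=m_jN_j.$$
\par By Proposition \ref{prop}$(i)$, $g_j$ is a Dirichlet polynomial with spectrum in $\mathcal B_j=[K_j,M_jK_jN_j]$, where $K_j=\lfloor\sqrt{N_j}\rfloor$. Also $n_j\in\mathcal B_j$. By \eqref{bound} we have $|g_j|\leq h_j$, and so $\sigma_j<1$. If $N_j$ is large, then $\mathcal B_{j-1}\prec\mathcal B_j$ and, by Proposition \ref{prop}$(iv)$, $\int\sigma_j<\epsilon$.
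\par Moreover,
$$S_{n_j}(g_j,s)=\frac1\pi\sum_r\widehat{h_j}(r)(m_jr)^{-s}S_{N_j/r}(Q_{N_j},s).$$
We estimate the term $r=1$ by Proposition \ref{prop}$(ii)$, and the finitely many other terms by Proposition \ref{prop}$(iii)$. For large $N_j$ this gives
\begin{equation}\label{block}
|S_{n_j}(g_j,it)|\geq\frac{1-\epsilon}\pi\Big(\frac12\log N_j-2-3|t|\Big)-A_j,\qquad t\in\mathbb R,
\end{equation}
where $A_j\geq0$ depends only on $h_j$. Finally we require
\begin{equation}\label{big}
\log N_j\geq j(A_j+\log m_j+1).
\end{equation}
This completes the inductive step.
\begin{theorem}\label{thdiv}
For every $0<\epsilon<1$ there are $f\in\mathcal H^\infty$ with $\|f\|_\infty\leq1$ and integers $n_1<n_2<\ldots$ such that, for every $T>0$,
$$\varliminf_{j\to+\infty}\,\min_{|t|\leq T}\frac{|S_{n_j}(f,it)|}{\log n_j}\geq\frac{1-\epsilon}{2\pi}.$$
\end{theorem}
\begin{proof}
By \eqref{sigma}, the series $f=\sum_jg_j$ converges boundedly on $G$ and $|f|\leq1$. Its Fourier coefficients can be computed term by term, so $f\in\mathcal H^\infty$. The order of the blocks gives
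$$S_{n_j}f=g_1+\cdots+g_{j-1}+S_{n_j}g_j,$$
and $|g_1+\cdots+g_{j-1}|<1$ on $G$. By \eqref{big}, $\log n_j\sim\log N_j$ and $A_j=o(\log N_j)$. The result follows from \eqref{block}.
\end{proof}
\par The same blocks give the exact rate of divergence in $\mathcal A$.
\begin{corollary}\label{cora}
(a) If $f\in\mathcal A$, then $\|S_Nf\|_\infty=o(\log N)$.\newline
(b) If $\omega_N>0$ and $\omega_N\to0$, then there is $f\in\mathcal A$ such that
$$\varlimsup_{N\to+\infty}\frac{|S_N(f,it)|}{\omega_N\log N}=+\infty\qquad\text{for every real }t.$$
\end{corollary}
\begin{proof}
(a) For every Dirichlet polynomial $g$ and all large $N$,
$$\|S_Nf\|_\infty\leq\|g\|_\infty+\Lambda_\infty(N)\|f-g\|_\infty.$$
We apply Theorem \ref{thinf} and let $g$ tend to $f$.\newline
(b) We take $\epsilon=\frac12$ in the construction and set
$$f=\sum_{j=1}^{+\infty}\delta_jg_j,\qquad\delta_j=\max\{\omega_{n_j},1/\log n_j\}^{1/2}.$$
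Since $\delta_j\to0$ and $\sum_j|g_j|\leq1$, the series converges uniformly on $G$, and so $f\in\mathcal A$. As before, for fixed $t$ and large $j$,
$$|S_{n_j}(f,it)|\geq\frac{\delta_j\log n_j}{5\pi}-\max_l\delta_l.$$
It remains to note that $\delta_j\log n_j\to+\infty$ and $\delta_j/\omega_{n_j}\to+\infty$.
\end{proof}

\section{The Lebesgue constants of $\mathcal H^1$.}

\par For a trigonometric polynomial $u$ we define
$$\Pi u=\sum_{r\leq1}\widehat u(r)\chi(r),\qquad\widetilde u=-i\sum_r\sgn(\log r)\widehat u(r)\chi(r).$$
Then $\widetilde u$ is real when $u$ is real, and
\begin{equation}\label{proj}
2\Pi u=u-i\widetilde u+\widehat u(1).
\end{equation}
If $f$ is a Dirichlet polynomial, then $S_Nf=\chi(N)\Pi\big(\overline{\chi(N)}f\big)$.
\par The trigonometric polynomials with spectrum in $(0,1]$ form an algebra on which the integral is multiplicative. Hence, if $g$ belongs to this algebra and $\Theta$ is holomorphic near a closed disc which contains the range of $g$, then
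\begin{equation}\label{mult}
\int\Theta(g)=\Theta\Big(\int g\Big).
\end{equation}
\par With \eqref{mult}, the proofs of the theorems of M. Riesz and Zygmund carry over from the circle to $G$. We give them, since we need the constants.
\begin{proposition}\label{llogl}
Let $u$ be a trigonometric polynomial.\newline
(a) If $u\geq0$ and $\int u=1$, then $\|\Pi u\|_1\geq\frac1\pi\int u\log u$.\newline
(b) For every $0<\lambda<\frac\pi2$,
$$\|\Pi u\|_1\leq\frac1{2\lambda}\int|u|\log^+|u|+\|u\|_1+\frac\pi{2\lambda\cos\lambda}.$$
\end{proposition}
\begin{proof}
(a) Let $\eta>0$ and $g=2\Pi u-1+\eta$. By \eqref{proj}, $\re g=u+\eta$, so the range of $g$ lies in a closed disc inside the right half-plane. We apply \eqref{mult} to $\Theta(w)=w\log w$ and take real parts:
$$\int(u+\eta)\log|g|=(1+\eta)\log(1+\eta)+\int\im g\cdot\arg g.$$
Here $|g|\geq u+\eta$, $|\arg g|\leq\frac\pi2$ and $|\im g|\leq2|\Pi u|$. Letting $\eta\to0$, we get $\int u\log u\leq\pi\|\Pi u\|_1$.\newline
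(b) Let $v$ be a real trigonometric polynomial with $|v|\leq1$. We apply \eqref{mult} to $g=v-i\widetilde v$ and $\Theta(w)=e^{\pm i\lambda w}$. The real parts give $\int e^{\pm\lambda\widetilde v}\cos\lambda v\leq1$, and hence
$$\int e^{\lambda|\widetilde v|}\leq\frac2{\cos\lambda}.$$
If $u$ is real, then the inequality $xy\leq x\log^+x+e^y$, for $x,y\geq0$, implies
$$\int\widetilde u\,v=-\int u\,\widetilde v\leq\frac1\lambda\int|u|\log^+|u|+\frac2{\lambda\cos\lambda}.$$
The supremum of the left side over all such $v$ is $\|\widetilde u\|_1$.
\par If $u$ is complex, we apply this to $\re(e^{i\alpha}u)$, bound $\log^+|\re(e^{i\alpha}u)|$ by $\log^+|u|$, and average over $\alpha$. Since the mean of $|\re(e^{i\alpha}w)|$ is $\frac2\pi|w|$, we get
$$\|\widetilde u\|_1\leq\frac1\lambda\int|u|\log^+|u|+\frac\pi{\lambda\cos\lambda}.$$
Now (b) follows from \eqref{proj}.
\end{proof}
\par We turn to the polynomials which replace $Q_N$. Let $N$ be large, and let $D$ be the largest integer for which $n_0=p_1\cdots p_D\leq N^{2/3}$. By the prime number theorem, $D\sim\frac23L(N)$. We consider the Riesz product
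$$u(\chi)=\prod_{j=1}^D\big(1+\re\chi(p_j)\big).$$
It is nonnegative and $\int u=1$. The Fourier series of $\log(1+\cos\theta)$ begins with $-\log2+2\cos\theta$, so the mean of $(1+\cos\theta)\log(1+\cos\theta)$ is $1-\log2$. Thus $\int u\log u=(1-\log2)D$, and Proposition \ref{llogl}(a) gives
\begin{equation}\label{riesz}
\|\Pi u\|_1\geq\frac{1-\log2}\pi\,D.
\end{equation}
\par We shift $u$ by setting $m=\lfloor N/n_0\rfloor$ and $F_N=\chi(mn_0)u$. This is the Dirichlet polynomial
$$F_N(s)=2^{-D}m^{-s}\prod_{j=1}^D(1+p_j^{-s})^2,$$
and
\begin{equation}\label{FN}
\|F_N\|_1=1,\qquad\spec(F_N)\subseteq\big[\lfloor N^{1/3}\rfloor,N^{5/3}\big].
\end{equation}
\par We claim that $S_N$ cuts $F_N$ exactly at its centre $mn_0$. If $r\leq1$, then $mn_0r\leq N$. If $r>1$ belongs to $\spec(u)$, then $r=a/b$ with integers $a>b$ such that $ab$ divides $n_0$. Hence $b<\sqrt{n_0}\leq N/n_0$, and so $b\leq m$. It follows that
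$$mn_0r\geq mn_0\Big(1+\frac1b\Big)\geq(m+1)n_0>N.$$
This proves the claim. Therefore $S_NF_N=\chi(mn_0)\Pi u$, and \eqref{riesz} gives
\begin{equation}\label{low1}
\|S_NF_N\|_1\geq\Big(\frac{2(1-\log2)}{3\pi}+o(1)\Big)L(N).
\end{equation}
\par For the upper bound we must estimate the integral in Proposition \ref{llogl}(b). We use Weissler's inequality \cite{W} in the multivariable form of Bayart \cite{Ba}: if $R$ is a polynomial in finitely many complex variables and $q>1$, then
\begin{equation}\label{weis}
\|R(q^{-1/2}z)\|_q\leq\|R\|_1,
\end{equation}
where the norms are taken on the torus.
\begin{proposition}\label{ent}
If $F$ is a Dirichlet polynomial with spectrum in $[1,X]$ and $\|F\|_1\leq1$, then
$$\int|F|\log^+|F|\leq\Big(\frac12+o(1)\Big)L(X)$$
as $X\to+\infty$, uniformly in $F$.
\end{proposition}
\begin{proof}
First let $R$ be a polynomial of total degree at most $k$ with $\|R\|_1=1$. The homogeneous polynomial $z_0^kR(z/z_0)$ has the same norms as $R$, so \eqref{weis} gives $\|R\|_q\leq q^{k/2}$. By Jensen's inequality for the probability measure with density $|R|$,
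$$(q-1)\int|R|\log|R|\leq\log\int|R|^q\leq\frac{kq}2\log q.$$
Letting $q\to1$, we obtain
\begin{equation}\label{deg}
\int|R|\log|R|\leq\frac k2.
\end{equation}
\par Now we may assume that $\|F\|_1=1$. Let $y=\log X/(\log\log X)^3$. We write $F=F(w,z)$, where $w$ stands for the values of $\chi$ at the primes up to $y$, and $z$ for its values at the primes in $(y,X]$. The total degree of $F$ in $z$ is at most
$$k=\Big\lfloor\frac{\log X}{\log y}\Big\rfloor\sim L(X).$$
The number $M$ of monomials in $w$ which occur in $F$ is at most $(1+\log_2X)^y$, and so $\log M=o(L(X))$.
\par The coefficient of each of these monomials is a polynomial in $z$ with $L^1$ norm at most $1$. Hence $H(w)=\int|F(w,z)|\,dz$ satisfies $H\leq M$, while $\int H(w)\,dw=1$. Applying \eqref{deg} to $F(w,\cdot)/H(w)$ whenever $H(w)>0$, we get
$$\int|F|\log|F|\leq\int H(w)\Big(\frac k2+\log H(w)\Big)dw\leq\frac k2+\log M.$$
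Finally, $x\log^+x\leq x\log x+1$ for $x\geq0$.
\end{proof}
\begin{theorem}\label{thone}
We have
$$\frac{2(1-\log2)}{3\pi}\leq\varliminf_{N\to+\infty}\frac{\Lambda_1(N)}{L(N)},\qquad\frac{1-\log2}\pi\leq\varlimsup_{N\to+\infty}\frac{\Lambda_1(N)}{L(N)}\leq\frac1{2\pi}.$$
\end{theorem}
\begin{proof}
The first inequality follows from \eqref{FN} and \eqref{low1}. For the second we take $N=p_1\cdots p_D$ and $f=\chi(N)u$, with $u$ the Riesz product above. Then $\|S_Nf\|_1=\|\Pi u\|_1$ and $D\sim L(N)$, so \eqref{riesz} applies.
\par For the last inequality we fix $0<\delta<\frac12$ and $0<\lambda<\frac\pi2$. Let $f\in\mathcal H^1$ with $\|f\|_1=1$, and set
$$\phi=\phi_{(1-\delta)\log N,\,\delta\log N},\qquad\psi(x)=\max\Big\{0,\,1-\frac{|x-\log N|}{\delta\log N}\Big\}.$$
We have $\phi+\psi=1$ on $[0,\log N]$ and $\phi=0$ to the right of this interval. Hence
$$S_Nf=f_\phi+S_Nf_\psi.$$
\par By \eqref{trap}, $\|f_\phi\|_1\leq\frac1\pi\log\frac1\delta+3$. The kernel of $\psi$ is a modulated Fej\'er kernel, so \eqref{conv} gives $\|f_\psi\|_1\leq1$. Also $\spec(f_\psi)\subseteq[1,N^{1+\delta}]$. We apply Proposition \ref{llogl}(b) to $\overline{\chi(N)}f_\psi$ and then Proposition \ref{ent} to $f_\psi$. This yields
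$$\|S_Nf\|_1\leq\Big(\frac{1+\delta}{4\lambda}+o(1)\Big)L(N),$$
uniformly in $f$. It remains to let $\delta\to0$ and $\lambda\to\frac\pi2$.
\end{proof}
\begin{corollary}
Every $f\in\mathcal H^1$ satisfies $\|S_Nf\|_1=o(L(N))$. If $\omega_N>0$ and $\omega_N\to0$, then there is $f\in\mathcal H^1$ with
$$\varlimsup_{N\to+\infty}\frac{\|S_Nf\|_1}{\omega_NL(N)}=+\infty.$$
\end{corollary}
\begin{proof}
The Dirichlet polynomials are dense in $\mathcal H^1$, so the first statement follows as in Corollary \ref{cora}(a).
\par For the second we choose $N_j$ such that $\omega_{N_j}\leq4^{-j}$, $L(N_j)\geq4^j$, and the corresponding intervals in \eqref{FN} form blocks $\mathcal B_1\prec\mathcal B_2\prec\ldots\,$. Then $f=\sum_j2^{-j}F_{N_j}$ belongs to $\mathcal H^1$ and
$$\|S_{N_j}f\|_1\geq2^{-j}\|S_{N_j}F_{N_j}\|_1-1.$$
We conclude by \eqref{low1}.
\end{proof}

\section{Series which involve finitely many primes.}

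\par When the number of primes is fixed, our upper and lower estimates meet. The next theorem supplies the sharp constant in the result of \cite{KQSS} mentioned in the introduction.
\begin{theorem}
For every $d\geq1$, and for both $p=1$ and $p=\infty$,
$$\varlimsup_{N\to+\infty}\frac{\Lambda_{p,d}(N)}{\log\log N}=\frac d\pi.$$
\end{theorem}
\begin{proof}
Let $\Phi_k$ be the Fej\'er kernel on $\mathbb T$, with coefficients $\max\{0,1-|l|/k\}$, $l\in\mathbb Z$. For the lower bounds we take $N=(p_1\cdots p_d)^k$ with $k\to+\infty$, so that $\log k\sim\log\log N$.
\par Let $a_1<\cdots<a_K$ be the $K=(k+1)^d$ divisors of $N$, and let $b_j=N/a_j$. These sequences are interlaced at $N$, and their polynomial $Q$ belongs to $\mathcal H_d^\infty$. By \eqref{bound} and \eqref{large},
$$\Lambda_{\infty,d}(N)\geq\frac{d\log k-1}\pi.$$
\par Next let $u(\chi)=\prod_{j=1}^d\Phi_k(\chi(p_j))$. Then $f=\chi(N)u$ belongs to $\mathcal H^1_d$, $\|f\|_1=1$ and $S_Nf=\chi(N)\Pi u$. Since $\Phi_k^{1/2}=k^{-1/2}|1+z+\cdots+z^{k-1}|$, its mean is at most $Ck^{-1/2}\log k$. By Jensen's inequality,
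$$\int_{\mathbb T}\Phi_k\log\Phi_k\geq-2\log\int_{\mathbb T}\Phi_k^{1/2}\geq(1-o(1))\log k.$$
Proposition \ref{llogl}(a) now gives $\Lambda_{1,d}(N)\geq(\frac d\pi-o(1))\log k$.
\par For the upper bound let $N$ be arbitrary and $k=\lceil\log_2N\rceil$. We fix an integer $A\geq2$ and consider
$$V=\frac{A\Phi_{Ak}-\Phi_k}{A-1},\qquad W(\chi)=\prod_{j=1}^dV(\chi(p_j)).$$
The coefficients of $V$ lie in $[0,1]$, equal $1$ for $|l|\leq k$ and vanish for $|l|\geq Ak$. Hence
$$\|W\|_1\leq\Big(\frac{A+1}{A-1}\Big)^d,\qquad\|W\|_\infty\leq(2Ak)^d.$$
\par Also $\widehat W(n)=1$ for every $n\leq N$ whose prime factors are among $p_1,\ldots,p_d$. Therefore $S_N$ acts on $\mathcal H^p_d$ as convolution with $\chi(N)\Pi\big(\overline{\chi(N)}W\big)$. By Proposition \ref{llogl}(b),
$$\varlimsup_{N\to+\infty}\frac{\Lambda_{p,d}(N)}{\log\log N}\leq\frac d{2\lambda}\Big(\frac{A+1}{A-1}\Big)^d.$$
We let $A\to+\infty$ and $\lambda\to\frac\pi2$.
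\end{proof}
\par We end with three questions which we have not been able to answer.
\par I. {\it Does $\Lambda_\infty(N)/\log N$ converge, and to which number in $[\frac1{2\pi},\frac1\pi]$?}\newline
Every interlaced pair satisfies $j(K-j+1)\leq a_jb_j\leq N$, and so $K\leq2\sqrt N$. Hence a better choice of the pair cannot improve our constant.
\par II. {\it Does $\Lambda_1(N)/L(N)$ converge, and is its limit $\frac1{2\pi}$?}
\par III. {\it Find the asymptotic behaviour of $\log\|S_N\|$ on $\mathcal H^p$ for $0<p<1$.}\newline
Estimates in this range are given in \cite{BBSS}.

\end{document}
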